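\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BL}{\mathbb L}
\newcommand{\BV}{\mathbb V}
\newcommand{\BW}{\mathbb W}
\newcommand{\BT}{\mathbb T}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}
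\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CW}{\mathcal W}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\LS}{\on{LocSys}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\uHom}{\ul{\on{Hom}}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\Whit}{\on{Whit}}
\newcommand{\Res}{\on{Res}}
\newcommand{\wt}{\on{wt}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\md}{\text{-mod}}
\newcommand{\ppart}{(\!(t)\!)}

\begin{document}

\title[Local systems and Kac-Moody representations]
{Local systems on the punctured disc and representations of affine Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}

Let $\fg$ be a simple Lie algebra with dual Coxeter number $h$, and let $\hg_k\md$ be the renormalized derived category of smooth modules over its affinization at level $k$. Let $\LS$ be the stack of de Rham local systems on the formal punctured disc for the Langlands dual group. The program of Frenkel and Gaitsgory \cite{FG1} predicts that categories of Kac-Moody modules are described by coherent sheaves on $\LS$ and on spaces lying over it.

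Their paper \cite{FG2} carries this out at the critical level $k=-h$, for Iwahori-monodromic modules whose central character is an oper with a nilpotent singularity. This description is limited in two ways. Only local systems with a regular singularity and unipotent monodromy occur. Moreover, they occur only through opers, because the link between the two sides is the Feigin-Frenkel center, which disappears when the level is changed.

For simply laced $\fg$ we prove an equivalence in which the whole of $\LS$ appears. Poles of every order are allowed, and the irregular type varies in families. The equivalence holds one step away from the critical level.

\subsection{Local systems}

Let $G$ be the simply connected group of a simply laced $\fg$; up to isogeny it is its own Langlands dual. We have $\LS=\on{Conn}/G\ppart$, where $\on{Conn}$ is the space of connections $d+A$ with $A\in\fg\ppart dt$. The basic central extension of $G\ppart$ defines a $\mathbb G_m$-gerbe on $\LS$. Let $\IndCoh(\LS)_{tw}$ be the category of ind-coherent sheaves of weight $-1$ on this gerbe on which the center of $G$ acts trivially.

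Let $\BL$ be the basic level one vertex algebra. Its invariants $\BL^G$ form the principal $W$-algebra of central charge $\on{rk}\fg$. Main Theorem \ref{main ls} asserts that
\begin{equation}\label{intro}
\IndCoh(\LS)_{tw}\ \simeq\ \bD_{ren}(\BL^G\md)\ \simeq\ \Whit(\hg_{-h+1}\md).
\end{equation}
The middle term is the renormalized derived category of all smooth $\BL^G$-modules, and $\Whit$ is the Whittaker category. The first equivalence is the new one; the second is Raskin's affine Skryabin theorem \cite{Ra1}.

The functor is an integral transform. Each connection turns $\BL$ into an $\BL^G$-module, and these modules form a twisted bundle on $\LS$. One tensors with this bundle and takes global sections.

At the critical level, \cite{Ra1} identifies the Whittaker category with sheaves on opers. So \eqref{intro} says that raising the level by one replaces opers by the underlying local systems. For $\fg=\mathfrak{sl}_2$ it identifies the derived category of smooth Virasoro modules of central charge $1$ with twisted sheaves on the stack of all formal $SL_2$-connections.

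\subsection{Harish-Chandra bimodules}

Functions on $\on{Conn}$ are the limit of the enveloping algebra of $\hg_k$ as $k\to\infty$. We prove \eqref{intro} as a case of Main Theorem \ref{main}, which holds for every $k\in\mathbb P^1$.

For finite $k$, sheaves on $\LS$ are replaced by affine Harish-Chandra bimodules between the levels $k+1$ and $k$. We show that these are equivalent to modules over the commutant of the diagonal currents in $V^k(\fg)\otimes\BL$. For $k+h\notin\mathbb Q_{\le0}$ this gives the category $\Whit(\hg_\ell\md)$, where
$$\frac1{\ell+h}=\frac1{k+h}+1 .$$
For $k=-h$ it gives sheaves on the ind-scheme of all opers (Main Theorem \ref{main hc}). These equivalences are the local categorical form of the relation $(ST)^3=1$ in the quantum Langlands duality group; see \cite{Ga,FGa} for this conjectural framework.

The same proof covers the classical limit. There it identifies twisted sheaves on the stack of Higgs fields on the punctured disc with sheaves on the local Hitchin base.

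\subsection{The method}

Suppose that a reductive group $H$ acts on an affine variety $X$. Taking invariant sections sends sheaves on $X/H$ to $\CO(X)^H$-modules. This is rarely an equivalence, since stabilizers have non-trivial representations. In the classical limit of our situation the generic stabilizers are loop groups of tori. The level one twist makes them Heisenberg groups, whose representations are essentially unique. This suggests the theorem, but the proof follows a different route.

Let $\CP_n$ be the direct image to $\LS$ of the structure sheaf of the space of connections with a pole of order at most $n$. We first show that the $\CP_n$ generate. The reason is that at level one the affine Weyl group acts transitively on the root lattice.

We then pass to $\hbar$-connections, where the $\CP_n$ acquire a bigrading. The main point is that, for a suitable ordering of the degrees, the shifts of a given $\CP_n$ form an \emph{exceptional collection}. Morphisms between them are computed on the affine Grassmannian. On the orbit of $t^\lambda$ two contributions quadratic in $\lambda$ cancel, and the remaining term $(\lambda,\lambda)/2$, which comes from the twist, is positive. Thus we never classify formal connections, and the order of the pole plays no role.

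\subsection{Earlier work}

Equivalences involving the whole de Rham stack are known for tori; see \cite{Be,HR}. Compact generation of $\on{QCoh}(\LS)$ for reductive groups is proved in \cite{Ra3}. For non-abelian groups, the equivalences with coherent sheaves that we know of in the literature are either tamely ramified, as in \cite{FG2,Bez,RY}, or involve opers in place of local systems, as in \cite{Ra1}. Tamely ramified blocks of affine Harish-Chandra bimodules are studied in \cite{CD}.

At the level of vertex algebras, the coset construction is due to Goddard, Kent and Olive \cite{GKO} and to Arakawa, Creutzig and Linshaw \cite{ACL}. Twisting a vertex algebra by a possibly irregular connection is studied by Feigin and Lentner \cite{FL}. A relation between the Virasoro algebra of central charge $1$ and rank two connections appears in \cite{ILT}.

Our main external input is a vanishing theorem of Fishel, Grojnowski and Teleman \cite{FGT}, which we use in the form proved by Slofstra \cite{Sl}. The special role of level one for simply laced groups is already visible in the computation of Dolbeault cohomology in \cite{FGT}. The rank one step of Sect.~\ref{s:gen} is in the spirit of \cite{BR}. The way Sect.~\ref{s:end} recovers a derived category from a t-structure follows \cite{FG2} and \cite{Ra1}.

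We do not treat groups that are not simply laced. We also do not prove the conjectural description of \emph{untwisted} sheaves on $\LS$ by bi-Whittaker D-modules on the loop group; the twist is essential to our argument.

\subsection{Contents}

Part I contains the constructions. In Sect.~\ref{s:cat} we define the twisted equivariant categories, and in Sect.~\ref{s:coset} the coset algebra and its standard modules. In Sect.~\ref{s:functor} we construct the functor and state the main theorems.

Part II contains the proofs. Sect.~\ref{s:gen} proves generation, and Sect.~\ref{s:weights} the estimate of weights. Sect.~\ref{s:koszul} compares the $\CP_n$ for different $n$, and Sect.~\ref{s:end} concludes.

\subsection{Notation}

We work over $\BC$. The group $G$ is simple, simply connected and simply laced, with center $Z$, Borel subgroup $B$ and maximal torus $T$. The invariant form is normalized by $(\alpha,\alpha)=2$ for roots $\alpha$. It identifies the root lattice $\mathsf Q$ with the cocharacter lattice of $T$. The highest root is $\theta$. We fix homogeneous generators $p_1,\dots,p_r$ of $\CO(\fg)^G$, of degrees $d_1,\dots,d_r$.

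Let $\widehat G$ be the basic central extension of $G\ppart$; it splits over $G[[t]]$. Put $\bG=\widehat G/Z$. Let $\bI\subset\bK\subset\bG$ be the subgroups lying over the Iwahori subgroup and over $G[[t]]$. The ind-schemes $\widehat G$ and $\Gr=\bG/\bK$ are reduced \cite{LS}. The group $\bG$ acts on $\BL$, and the orbit of the vacuum line $\BC|0\rangle$ embeds $\Gr$ into $\mathbb P(\BL)$. We write $\CL^{-1}\subset\BL\otimes\CO_{\Gr}$ for the tautological line bundle.

Triangulated categories are DG categories, and $\Hom$ denotes the complex of morphisms. Group cohomology $C^\bullet(H,-)$ is algebraic. Lie algebra cohomology is computed with continuous cochains.

\bigskip
\centerline{\bf\large Part I: Constructions}

\section{Twisted equivariant categories}\label{s:cat}

\subsection{}

Fix $c=(\eta,\zeta)\in\BC^2$. Let $U^\hbar$ be the $\BC[\hbar]$-algebra generated by symbols $\ul x$, linear in $x\in\fg\ppart$, with the relations
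$$[\ul x,\ul y]=\eta\hbar\left(\ul{[x,y]}+\zeta\hbar\Res(dx,y)\right).$$
The loop group acts on it by
\begin{equation}\label{gauge}
g\cdot\ul x=\ul{\on{Ad}_g x}+\zeta\hbar\Res(x,g^{-1}dg).
\end{equation}
All modules are assumed smooth: each vector is killed by $\ul{t^n\fg[[t]]}$ for some $n$. For $n\ge0$ put
$$\BV_n^\hbar=U^\hbar/U^\hbar\cdot\ul{t^n\fg[[t]]}.$$
We drop the superscript after setting $\hbar=1$, and we write a bar for reduction modulo $\hbar$. Thus $\ol\BV_n$ is the algebra of functions on $t^{-n}\fg[[t]]$ with the adjoint action of $G[[t]]$, where $\ul x(A)=\Res(x,A)dt$.

There are three cases of interest.
\begin{itemize}
\item For $c=(1,k)$, $U$-modules are $\hg$-modules of level $k$.
\item For $c=(0,1)$, they are sheaves on $\on{Conn}$, and \eqref{gauge} is the gauge action.
\item For $c=(0,0)$, they are sheaves on $\fg\ppart dt$, with the adjoint action.
\end{itemize}

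\subsection{}

An equivariant object is called \emph{twisted} if the central $\mathbb G_m\subset\bG$ acts on it with weight $-1$. We regard $G[[t]]/Z$-equivariant objects as twisted $\bK$-equivariant ones by means of the splitting.

Let $Y$ be a projective scheme with an action of $G[[t]]/Z$. Let $\CA(Y)$ be the abelian category of twisted $\bK$-equivariant quasi-coherent sheaves on $Y$ with a compatible smooth action of $U$. Let $\CC^f(Y)\subset\bD^+(\CA(Y))$ be the thick subcategory generated by the objects $\mathcal G\otimes\BV_n$, where $\mathcal G$ is an equivariant coherent sheaf. Let $\CC(Y)$ be its ind-completion. This is the renormalization procedure of \cite[Sect.~22]{FG2}. For ind-projective $Y$ we take the colimit over closed subschemes.

\begin{lem}\label{frame}
The category $\CC(Y)$ depends only on the $\bG$-ind-scheme $\bG\times^\bK Y$. A $\bG$-map between such ind-schemes induces a direct image functor, which preserves compact objects.
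\end{lem}

\begin{proof}
A second presentation of $\bG\times^\bK Y$ in this form is given by a $\bK$-map $Y\to\Gr$. To pass to it, one twists the module at a point over $g\bK$ by $g$. This identifies the two abelian categories.

The twist of $\BV_n$ is the family of modules induced from the subalgebras $g\cdot\ul{t^n\fg[[t]]}$. For projective $Y$ they all contain a fixed $\ul{t^N\fg[[t]]}$, with finite codimension. The relative Chevalley complex is a finite resolution of this family, and its terms are finite extensions of objects $\mathcal G\otimes\BV_N$. So the subcategories $\CC^f$ also agree.

Given a $\bG$-map, choose a presentation of the target and use the induced presentation of the source. The map then comes from a proper $\bK$-map $f$, and the direct image sends $\mathcal G\otimes\BV_n$ to $Rf_*\mathcal G\otimes\BV_n$.
\end{proof}

\subsection{}

The ind-schemes $\Gr^{j+1}=\bG\times^\bK\Gr^j$ form a simplicial $\bG$-ind-scheme. We define
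$$\CH_c=\colim_{[j]\in\Delta^{op}}\ \CC(\Gr^j),$$
the colimit of cocomplete categories under direct images. Let $\pi_*:\CC(\on{pt})\to\CH_c$ be the tautological functor. For a finite-dimensional representation $\rho$ of $G/Z$ put
$$\CP_{n,\rho}=\pi_*(\BV_n\otimes\rho),\qquad\CP_n=\pi_*(\BV_n).$$
For an $\bI$-equivariant object $M$ put $\pi_\bI(M)=\pi_*(\Ind_\bI^\bK M)$, where induction is derived.

For $c=(0,1)$, this is the definition of $\IndCoh(\LS)_{tw}$ by descent along the ind-proper map $\on{Conn}/G[[t]]\to\LS$. In general, $\CH_c$ is the category of twisted weak coinvariants of the loop group, in the language of \cite{Ra2}. For $c=(1,k)$ its objects are the affine Harish-Chandra bimodules that define equivariant functors $\hg_{k+1}\md\to\hg_k\md$, with trivial action of $Z$. We use only the explicit definition above.

Let $\rho_{\Gr}$ be the vector bundle on $\Gr$ associated with $\rho$. Let $\fl_n$ be the bundle of Lie algebras on $\Gr$ with fiber $g\cdot\ul{t^n\fg[[t]]}$ at $g\bK$.

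\begin{prop}\label{formal}
{\rm(a)} The objects $\CP_{n,\rho}$ with $n\ge2$ are compact and generate $\CH_c$.

{\rm(b)} For $M\in\CC^f(\on{pt})$ we have
\begin{equation}\label{hom}
\Hom(\CP_{n,\rho},\pi_*M)\simeq\colim_Y\,R\Gamma\left(Y/\bK,\ \omega_Y\otimes\CL^{-1}\otimes\rho_{\Gr}^*\otimes C^\bullet(\fl_n,M)\right).
\end{equation}
Here $Y$ runs over the Schubert varieties in $\Gr$, and $\omega_Y$ is the dualizing complex.

{\rm(c)} If $\bP\supset\bI$ is a parahoric subgroup, then $\pi_\bI(M)\simeq\pi_\bI(\Ind_\bI^\bP M)$ for every compact $\bI$-equivariant $M$.
\end{prop}

\begin{proof}
The colimit defining $\CH_c$ is also the limit along the right adjoints. The right adjoint of the direct image $\CC(Y\times\Gr)\to\CC(Y)$ is $-\boxtimes\omega_{\Gr}$. It is continuous and commutes with direct images in $Y$. So the Beck-Chevalley condition holds. By \cite[Theorem 4.7.5.2]{Lu}, the right adjoint $\pi^!$ of $\pi_*$ is continuous and conservative, and $\pi^!\pi_*\simeq q_{2*}q_1^!$. Here $q_1,q_2$ are the two projections from $\bK\backslash\bG/\bK$ to $\on{pt}/\bK$.

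Hence $\pi_*$ preserves compactness and its image generates. The category $\CC(\on{pt})$ is generated by the $\BV_n\otimes\rho$ with $n\geq2$, by the Chevalley resolution. This proves (a).

By adjunction we also get
$$\Hom(\pi_*M',\pi_*M)\simeq\colim_Y\Hom_{\CC(Y)}(q_2^*M',\omega_Y\otimes M).$$
The object $q_2^*(\BV_n\otimes\rho)$ is induced from $\fl_n$, acting trivially on $\CL\otimes\rho_{\Gr}$. This gives (b).

For (c), pull $M$ back to $\bI\backslash\bP/\bI$ along the first projection. Its direct images under the two projections to $\on{pt}/\bI$ are $M$ and $\Ind_\bI^\bP M$. The stack $\bI\backslash\bP/\bI$ maps to $\bK\backslash\bG/\bK$, and $\pi_*q_{1*}\simeq\pi_*q_{2*}$. So these direct images have the same image under $\pi_\bI$.
\end{proof}

\subsection{The graded version}\label{graded}

Grade $U^\hbar$ by $\BZ^2$, setting
$$\deg\ul{xt^j}=(-j,1)\quad(x\in\fg),\qquad\deg\hbar=(0,1).$$
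We call the first component the \emph{energy}. The space $\BL$ is graded by the energy $L_0\ge0$, with second component $0$. The corresponding torus $\BT=\mathbb G_m^2$ acts on $\bG$ through loop rotation.

Repeating the definitions for $U^\hbar$ and $\bG\rtimes\BT$ gives a category $\CH_c^\hbar$ and objects $\CP^\hbar_{n,\rho}$. Proposition \ref{formal} holds for them, provided that we include degree shifts. For $\chi\in\BZ^2$, let $X\langle\chi\rangle$ be the shift that moves degree $0$ to degree $\chi$. Put
$$\uHom(X,X')=\bigoplus_\chi\Hom(X\langle\chi\rangle,X'),\qquad
\ol X=\on{Cone}\left(\hbar:X\langle(0,1)\rangle\to X\right).$$

Setting $\hbar=1$ defines a functor $\CH_c^\hbar\to\CH_c$. By \eqref{hom}, the complex $\Hom(\CP_n,\CP_m)$ is obtained from $\uHom(\CP_n^\hbar,\CP_m^\hbar)$ by setting $\hbar=1$. This operation is exact on graded $\BC[\hbar]$-modules.

\section{The coset algebra}\label{s:coset}

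\subsection{}

For $A\in\fg\ppart$ write $p_i(A)=\sum_j p_{i,j}(A)\,t^{-j-1}$. The function $p_{i,j}$ has degree $(d_i-j-1,d_i)$, and it vanishes on $t^{-n}\fg[[t]]$ when $j\ge nd_i$. Put
$$A_n=\BC[p_{i,j}:\ j<nd_i].$$
This is the algebra of $G[[t]]$-invariants in $\ol\BV_n$; see \cite[Theorem B]{FGT}.

We use the following result of Slofstra \cite[Theorem 2.3]{Sl}, which extends the positive level vanishing theorem of \cite{FGT}. Let $\widehat{\mathfrak b}=\mathfrak h\oplus\widehat\fn$ be the completed Borel subalgebra of an affine Kac-Moody algebra. Let $L$ be an integrable irreducible highest weight module, and let $\mu$ be a dominant weight of $L$. Then
\begin{equation}\label{slofstra}
H^q\left(\widehat{\mathfrak b},\mathfrak h;\ L\otimes\on{Sym}(\widehat\fn^*)\otimes\BC_{-\mu}\right)=0\quad\text{for }q>0.
\end{equation}

\begin{prop}\label{vanishing}
The complex $C^\bullet(G[[t]],\BL\otimes\BV_n^\hbar)$ has cohomology only in degree $0$. This cohomology $\BW_n^\hbar$ is free over $\BC[\hbar]$, and $\BW_n^\hbar/\hbar=|0\rangle\otimes A_n$.
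\end{prop}

\begin{proof}
We first work modulo $\hbar$. Multiplication by $t^n$ then reduces us to $n=0$.

Apply \eqref{slofstra} to $L=\BL$ and to the weights $\mu=\Lambda_0-e\delta$, $e\ge0$. We find that $\BL\otimes\CO(\widehat\fn)$ has no higher cohomology for the Iwahori subgroup. The derived global functions on $T^*(G/B)$ are the functions on the nilpotent cone. So the induction of $\CO(\widehat\fn)$ to $G[[t]]$ is the quotient of $\ol\BV_0$ by the regular sequence of invariants $p_{1,-1},\dots,p_{r,-1}$.

Now use the following form of Nakayama's lemma. Let $C$ be a graded complex, with grading bounded below, and let $p$ be an endomorphism of positive degree. If $\on{Cone}(p)$ has no cohomology in positive degrees, then $p$ is surjective on $H^{>0}(C)$, and so $H^{>0}(C)=0$. Applying this $r$ times gives
$$H^{>0}(G[[t]],\BL\otimes\ol\BV_0)=0.$$

An element of $H^0$ is an equivariant polynomial map $f:\fg[[t]]\to\BL$. For $A\in\on{Lie}(T)[[t]]$, the vector $f(A)$ is fixed by $T[[t]]$. By the lattice realization of $\BL$ \cite{FK}, it lies in $\BC|0\rangle$. The conjugates of such $A$ are dense, and the line $\BC|0\rangle$ is $G[[t]]$-stable. Hence $f\in|0\rangle\otimes A_0$.

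Finally, apply the same form of Nakayama's lemma to $p=\hbar$. This gives the vanishing over $\BC[\hbar]$. The module $\BW_n^\hbar$ is torsion free and its second grading is bounded below, so it is free.
\end{proof}

\subsection{}\label{invariance}

The module $\BV_0^\hbar$ is a vertex algebra over $\BC[\hbar]$, and its modules are the smooth $U^\hbar$-modules. For $b\in\BL\otimes\BV_0^\hbar$, each mode $b_{(j)}$ is an element of $\lim_n\Hom_\BC(\BL,\BL\otimes\BV_n^\hbar)$. The group $\widehat G$ acts on this space, and for $x\in\fg$ we have
$$(xt^m)\cdot Y(b,z)=\sum_{i\ge0}\binom mi z^{m-i}\,Y(xt^i\cdot b,z).$$
When $\eta\hbar$ is invertible, this is the commutator formula for the diagonal currents. Both sides are polynomial in $\eta,\zeta,\hbar$, so it holds in general.

It follows that $\CW_c^\hbar:=\BW_0^\hbar$ is a vertex subalgebra of $\BL\otimes\BV_0^\hbar$, and that the modes of its elements are annihilated by $\hg$. These modes are therefore fixed by the root subgroups, which generate $\widehat G(\BC)$. Since $\widehat G$ is reduced, they are $\widehat G$-invariant. In particular, $\BW_n^\hbar$ is a $\CW_c^\hbar$-module. Setting $\hbar=1$, we obtain the \emph{coset algebra} and its \emph{standard modules}:
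$$\CW_c=(\BL\otimes\BV_0)^{G[[t]]},\qquad\BW_n=(\BL\otimes\BV_n)^{G[[t]]}.$$

Choose $w_i\in\CW_c^\hbar$ of degree $(d_i,d_i)$ lifting $p_{i,-1}$. Modulo $\hbar$, the mode $w_{i,(j)}$ is multiplication by $p_{i,j}$. Put $1_n=|0\rangle\otimes1\in\BW_n$. By Proposition \ref{vanishing}, the ordered monomials in the $w_{i,(j)}$ with $j<nd_i$, applied to $1_n$, form a basis of $\BW_n$. In particular, $\CW_c$ is freely generated by $w_1,\dots,w_r$.

\begin{lem}\label{universal}
For $n\ge1$ and any $\CW_c$-module $M$, evaluation at $1_n$ identifies the module maps $\BW_n\to M$ with the vectors of $M$ killed by all $w_{i,(j)}$ with $j\ge nd_i$.
\end{lem}

\begin{proof}
Every degree $(e,d)$ occurring in $\BL\otimes\BV_n^\hbar$ satisfies $e\ge-(n-1)d$. The vector $w_{i,(j)}1_n$ has degree $(d_i-j-1,d_i)$, so it vanishes for $j\ge nd_i$.

Conversely, let $v\in M$ be killed by these modes. Consider the submodule $M'\subset\BW_n\oplus M$ generated by $(1_n,v)$. Filter it by giving $w_{i,(j)}$ degree $d_i$. Since $\CW_c^\hbar/\hbar$ is commutative, $w_{i,(l)}w_{i'}$ is divisible by $\hbar$ for $l\ge0$. So it is a combination of normally ordered monomials of degree less than $d_i+d_{i'}$. By the commutator formula, the modes commute on $\on{gr}M'$.

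Thus $M'$ is spanned by the ordered monomials in the $w_{i,(j)}$ with $j<nd_i$. These are independent in $\BW_n$. Hence $M'\to\BW_n$ is an isomorphism, and $M'$ is the graph of the required map.
\end{proof}

Let $\CW_c\md$ be the abelian category of $\CW_c$-modules. By the lemma, every module is a quotient of a sum of standard ones. Define $\bD_{ren}(\CW_c\md)$ to be the ind-completion of the thick subcategory of $\bD^b(\CW_c\md)$ generated by the $\BW_n$, $n\ge0$.

\section{The functor of sections}\label{s:functor}

\subsection{}

For $M\in\CC^f(Y)$, the central $\mathbb G_m$ acts trivially on $\BL\otimes M$. Consider $R\Gamma(Y/\bK,\BL\otimes M)$. As $\BL$ is a representation of $\bG$, this functor does not depend on the presentation in Lemma \ref{frame}, and it commutes with direct images. We obtain a continuous functor
$$F:\CH_c\to\on{Vect},\qquad F(\pi_*M)=C^\bullet(G[[t]],\BL\otimes M)\quad\text{for }M\in\CC^f(\on{pt}).$$
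By Sect.~\ref{invariance}, each mode of each element of $\CW_c$ defines an endomorphism of $F$. By Proposition \ref{vanishing}, $F(\CP_n)=\BW_n$. The same construction gives a functor, also denoted $F$, from $\CH_c^\hbar$ to $\BZ^2$-graded complexes.

\begin{prop}\label{corep}
Evaluation at $1_n$ defines an isomorphism
$$\colim_n\Hom(\CP_n,X)\to F(X)$$
for all $X\in\CH_c$. The same holds in $\CH_c^\hbar$, with $\uHom$ in place of $\Hom$.
\end{prop}

\begin{proof}
Both sides are continuous, so we may take $X=\pi_*M$ with $M$ compact. Smoothness gives $\colim_nC^\bullet(\fl_n,M)\simeq\CO\otimes M$. By \eqref{hom}, the left side is therefore
$$\colim_Y\,C^\bullet\left(G[[t]],\ R\Gamma(Y,\omega_Y\otimes\CL^{-1})\otimes M\right).$$
The pullback $q_2^*(1_n)$ is the tautological section $g\mapsto g|0\rangle\otimes1$. So the evaluation map is induced by the inclusion $\CL^{-1}\to\BL\otimes\CO_Y$ and the trace $R\Gamma(Y,\omega_Y)\to\BC$.

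By Serre duality, $R\Gamma(Y,\omega_Y\otimes\CL^{-1})=R\Gamma(Y,\CL)^*$. By the theorem of Kumar and Mathieu \cite[Chapter VIII]{Ku}, this complex lies in degree $0$ and maps isomorphically onto the Demazure submodule of $\BL$ attached to $Y$. The union of these submodules is $\BL$.
\end{proof}

\subsection{}

We can now state the general result.

\begin{mainthm}\label{main}
For every $c\in\BC^2$, the functor $F$ lifts to an equivalence
$$\CH_c\simeq\bD_{ren}(\CW_c\md),$$
which sends $\CP_n$ to $\BW_n$.
\end{mainthm}

The proof occupies Part II. We now derive the statements of the Introduction from it.

\subsection{}\label{skryabin}

Let $W^\ell(\fg)$ be the universal principal $W$-algebra of level $\ell$. Raskin \cite[Sect.~4 and Theorem 5.1.1]{Ra1} identifies $\Whit(\hg_\ell\md)$ with the ind-completion of the subcategory of $\bD^+(W^\ell(\fg)\md)$ generated by his generalized vacuum modules. The $n$-th of these is cyclic, graded by energy, and filtered with associated graded $A_n$.

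Suppose that $\CW_c\simeq W^\ell(\fg)$. The degree count in the proof of Lemma \ref{universal} applies to Raskin's module and gives a map to it from $\BW_n$. This map is an isomorphism on associated graded spaces. Thus
$$\bD_{ren}(\CW_c\md)\simeq\Whit(\hg_\ell\md).$$

\subsection{}

Take $c=(0,1)$. Then $\BV_0$ is the algebra of functions on the space of regular connections, which is $G[[t]]/G$. Evaluation at the trivial connection is therefore an isomorphism of vertex algebras $\CW_c\simeq\BL^G$. It is known that $\BL^G\simeq W^{-h+1}(\fg)$; see \cite{FF2,FKRW}. We obtain:

\begin{mainthm}\label{main ls}
There are equivalences
$$\IndCoh(\LS)_{tw}\simeq\bD_{ren}(\BL^G\md)\simeq\Whit(\hg_{-h+1}\md).$$
\end{mainthm}

\subsection{}

Take $c=(1,k)$. If $k+h\notin\mathbb Q_{\le0}$, then $\CW_c\simeq W^\ell(\fg)$ with $\ell+h=(k+h)/(k+h+1)$, by \cite[Main Theorem 2]{ACL}.

If $k=-h$, then $\CW_c$ contains the center of $\BV_0$. Both have associated graded $A_0$, by \cite{FF1} and Proposition \ref{vanishing}, so they coincide. By \cite{FF1}, the modules $\BW_n$ are then the structure sheaves of an exhausting family of subschemes of the ind-scheme $\on{Op}$ of opers on the punctured disc. We obtain:

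\begin{mainthm}\label{main hc}
If $k+h\notin\mathbb Q_{\le0}$, the category $\CH_{(1,k)}$ of affine Harish-Chandra bimodules is equivalent to $\Whit(\hg_\ell\md)$, where $\ell+h=(k+h)/(k+h+1)$. At the critical level, $\CH_{(1,-h)}\simeq\IndCoh(\on{Op})$.
\end{mainthm}

Finally, for $c=(0,0)$ we have $\CW_c=A_0$ and $\BW_n=A_n$. Hence:

\begin{cor}
Twisted ind-coherent sheaves on $\fg\ppart dt/G\ppart$ with trivial action of $Z$ are equivalent to ind-coherent sheaves on the local Hitchin base $\colim_n\on{Spec}A_n$.
\end{cor}

\bigskip
\centerline{\bf\large Part II: Proofs}

\medskip

In Sects.~\ref{s:gen}--\ref{s:koszul} we work in $\CH_c^\hbar$ and write $\CP_{n,\rho}$ for $\CP_{n,\rho}^\hbar$. For $N\ge2$, let $\mathcal T_N\subset\CH_c^\hbar$ be the thick subcategory generated by the objects $\CP_N\langle\chi\rangle$, $\chi\in\BZ^2$.

\section{Generation}\label{s:gen}

\subsection{}

The aim of this section is the following.

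\begin{prop}\label{generation}
For $N\ge2$, $n\le N$ and any $\rho$, we have $\CP_{n,\rho}\in\mathcal T_N$.
\end{prop}

The Chevalley complex of $t^n\fg[[t]]/t^N\fg[[t]]$ reduces this to the case $n=N$. In the rest of the section we suppress degree shifts.

\subsection{}

Let $\bP\supset\bI$ be a parahoric subgroup. Let $\fp\subset\fg\ppart$ be the corresponding Lie algebra and $\fp^+$ its pro-nilpotent radical. Define $\mathfrak i^+$ in the same way for $\bI$. Let $\mathbf M$ be the reductive quotient of $\bP\rtimes\BT$, and let $\mathbf B\subset\mathbf M$ be the image of $\bI\rtimes\BT$. Put
$$\mathfrak m=t^{N-1}\fp/t^{N-1}\fp^+,\qquad\fn=t^{N-1}\mathfrak i^+/t^{N-1}\fp^+,\qquad S=\on{Sym}(\mathfrak m).$$

Since $N\ge2$, the Lie algebra $\mathfrak m$ is abelian and the cocycle vanishes on $t^{N-1}\fp$. The residue in \eqref{gauge} also vanishes for $x\in t^{N-1}\fp$ and $g\in\bP$. Induction from $t^{N-1}\fp$ therefore defines an exact functor $\iota$ from equivariant $S$-modules to equivariant $U^\hbar$-modules. It commutes with induction from $\mathbf B$ to $\mathbf M$, which corresponds to induction from $\bI$ to $\bP$.

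For $\nu\in\mathsf Q$, let $\BC_{-\nu}$ be the twisted character of $\bI$ on which $T$ acts by $-\nu$. Put
$$\CQ_\nu=\pi_\bI\left(U^\hbar/U^\hbar\cdot\ul{t^{N-1}\mathfrak i^+}\otimes\BC_{-\nu}\right).$$
By Proposition \ref{formal}(c), for every $\bP$ we have
\begin{equation}\label{Q}
\CQ_\nu\simeq\pi_\bI\,\iota(R_\nu),\qquad\text{where }R_\nu=\Ind_{\mathbf B}^{\mathbf M}(S/S\fn\otimes\BC_{-\nu}).
\end{equation}

\subsection{}

First take $\bP=\bK$. Then $R_0$ is the complex of derived global functions on the Grothendieck-Springer resolution of $\fg$. It equals $S\otimes_{S^G}\on{Sym}(\on{Lie}T)$, a finite sum of copies of $S$. Thus $\CQ_0$ is a finite sum of copies of $\CP_N$.

It also follows that $\CP_{N,\rho}$ is a direct summand of
$$\pi_\bI\,\iota(R_0\otimes\rho)\simeq\pi_\bI\,\iota(S/S\fn\otimes\rho).$$
The latter is a finite extension of objects $\CQ_\nu$. So it suffices to prove:

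\begin{lem}
Every $\CQ_\nu$ lies in the thick subcategory generated by $\CQ_0$.
\end{lem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_r$ be the simple roots and put $\alpha_0=-\theta$. The pairings of the level one weight $\Lambda_0+\nu$ with the affine simple coroots are
$$n_i(\nu)=(\alpha_i,\nu)\quad(i\ge1),\qquad n_0(\nu)=1-(\theta,\nu).$$
If all of them are non-negative, then $\nu$ is zero or minuscule. As $\nu\in\mathsf Q$, it is zero. Fix a point $x$ in the interior of the alcove $\{n_i\ge0\}$. We argue by induction on the distance from $\nu$ to $x$.

Let $\nu\ne0$, and choose $i$ with $n_i(\nu)=-n<0$. Take for $\bP$ the corresponding minimal parahoric, so that $\mathbf M$ has semisimple rank one. For $j\ge0$ with $j\equiv n\bmod 2$, let $E_j$ be the irreducible $\mathbf M$-module of dimension $j+1$ whose weights lie in $-\nu+\BZ\alpha_i$. Put $E_{-1}=0$.

The space $\fn$ is a line of weight $\alpha_i$. Use the resolution $S\otimes\fn\to S$ of $S/S\fn$ and the cohomology of line bundles on $\mathbb P^1$. For $\nu'\in\nu+\BZ\alpha_i$ this gives the following.
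\begin{itemize}
\item If $n_i(\nu')=j\ge1$, then $R_{\nu'}$ is the cone of a map $S\otimes E_{j-2}\to S\otimes E_j$.
\item If $n_i(\nu')=0$, then $R_{\nu'}$ is an extension of $S\otimes E_0$ by $S\otimes E_0$. It splits, because $\mathbf M$ is reductive.
\item If $n_i(\nu')=-j\le-1$, then $R_{\nu'}[1]$ is the cone of a map $S\otimes E_j\to S\otimes E_{j-2}$.
\end{itemize}
By the first two statements, the modules $S\otimes E_j$ with $j\le n$ lie in the thick subcategory generated by the $R_{\nu+s\alpha_i}$ with $n/2\le s\le n$. By the third, so does $R_\nu$. By \eqref{Q}, $\CQ_\nu$ lies in the thick subcategory generated by the corresponding $\CQ_{\nu+s\alpha_i}$.

The point $\nu+n\alpha_i$ is the reflection of $\nu$ in the wall $n_i=0$, which separates $\nu$ from $x$. So it is strictly closer to $x$ than $\nu$ is. By convexity, so is every $\nu+s\alpha_i$ with $0<s\le n$. This completes the induction.
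\end{proof}

\section{Estimate of weights}\label{s:weights}

\subsection{}\label{weight}

Fix an integer $N_0\ge2$ and an irrational number $\epsilon$ with $0<\epsilon<1/(2h)$. Define the \emph{weight} of a degree $(e,d)\in\BZ^2$ by
$$\wt(e,d)=e+ad,\qquad a=N_0-1+\epsilon.$$
Distinct degrees have distinct weights. We say that a graded complex has weights $\ge b$ if it is acyclic in every degree of weight less than $b$.

We have $\wt(\ul{xt^j})=a-j$ and $\wt(\hbar)=a>0$. So for $m\le N_0$ the modules $\BV_m^\hbar$ and $\BW_m^\hbar$ have weights $\ge0$. In each of them the part of weight $0$ is spanned by the generating vector.

\begin{prop}\label{estimate}
{\rm(a)} For each $\rho$ there is a constant $C$ such that $\uHom(\CP_{N,\rho},\CP_m)$ has weights $\ge-C$ for all $N\ge N_0\ge m$.

{\rm(b)} The complex $\uHom(\CP_{N_0},\CP_{N_0})$ has weights $\ge0$. Its part of weight $0$ is $\BC\cdot\on{id}$.
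\end{prop}

\begin{proof}
We estimate the term of \eqref{hom} attached to a Schubert variety $Y$, uniformly in $Y$.

Filter $\omega_Y$ by supports in the closures of the orbits $\Gr^\lambda=G[[t]]\,t^\lambda$. The local cohomology of $\omega_Y$ along $\Gr^\lambda$ is the colimit of the dualizing complexes of the infinitesimal neighborhoods of $\Gr^\lambda$ in $Y$. So it is filtered by the objects $\omega_{\Gr^\lambda}\otimes(\mathcal J^q/\mathcal J^{q+1})^*$, $q\ge0$, where $\mathcal J$ is the ideal of the orbit. The sheaves $\mathcal J^q/\mathcal J^{q+1}$ are vector bundles on the orbit, being equivariant.

Let $H_\lambda\subset G[[t]]$ be the stabilizer of $t^\lambda$. Up to cohomological shifts, our complex is built from the complexes $C^\bullet(H_\lambda,E_{\lambda,q})$, where $E_{\lambda,q}$ is the fiber at $t^\lambda$ of
$$\CL^{-1}\otimes\det T^*\Gr^\lambda\otimes(\mathcal J^q/\mathcal J^{q+1})^*\otimes\rho_{\Gr}^*\otimes\Lambda^\bullet(\fl_N^*)\otimes\BV_m^\hbar.$$
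The algebra $\CO(H_\lambda)$ is a quotient of $\CO(G[[t]])$, so it has weights $\ge0$. Hence a lower bound for the weights of $E_{\lambda,q}$ is also one for $C^\bullet(H_\lambda,E_{\lambda,q})$. Put $m_\alpha=|(\alpha,\lambda)|$, and consider the factors in turn.

\smallskip
(i) The fiber of $\CL^{-1}$ is the extremal line $t^\lambda|0\rangle\subset\BL$. It has weight $(\lambda,\lambda)/2$.

\smallskip
(ii) The tangent space of the orbit has basis $e_\alpha t^i$ with $0\le i<(\alpha,\lambda)$. So $\det T^*\Gr^\lambda$ has weight $\sum_{\alpha>0}\binom{m_\alpha}2$.

\smallskip
(iii) The fiber of $(\mathcal J^q/\mathcal J^{q+1})^*$ embeds into the $q$-th symmetric power of
$$\fg\ppart/(\fg[[t]]+\on{Ad}_{t^\lambda}\fg[[t]]).$$
This space is spanned by vectors $xt^j$ with $j<0$. So the factor has weights $\ge q$.

\smallskip
(iv) The weights of $\rho_{\Gr}^*$ are of the form $\pm(\mu,\lambda)$, where $\mu$ is a $T$-weight of $\rho$. They are $\ge-C_\rho|\lambda|$, for a constant $C_\rho$ that is zero when $\rho$ is trivial.

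\smallskip
(v) The fiber of $\fl_N$ is spanned by the $\ul{e_\alpha t^j}$ with $j\ge N+(\alpha,\lambda)$, together with Cartan elements with $j\ge N$. The vector dual to $\ul{xt^j}$ has weight $j-a$. This is negative only if $j=N_0-1-i$ with $i\ge0$, and then it equals $-(i+\epsilon)$. Since $N\ge N_0$, this requires $i<-(\alpha,\lambda)$. Each generator occurs at most once in an exterior monomial. So $\Lambda^\bullet(\fl_N^*)$ has weights
$$\ge-\sum_{\alpha>0}\left(\binom{m_\alpha}2+\epsilon\,m_\alpha\right).$$

(vi) The module $\BV_m^\hbar$ has weights $\ge0$.

\smallskip
The binomial terms in (ii) and (v) cancel. Also $\sum_{\alpha>0}m_\alpha\le\sum_{\alpha>0}m_\alpha^2=h(\lambda,\lambda)$. Therefore $E_{\lambda,q}$ has weights
$$\ge\left(\tfrac12-\epsilon h\right)(\lambda,\lambda)-C_\rho|\lambda|+q.$$
This is bounded below independently of $\lambda$, $q$, $Y$ and $N$, which proves (a).

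For trivial $\rho$ the bound is positive unless $\lambda=0$ and $q=0$. In that case, with $N=m=N_0$, we have $E_{0,0}=C^\bullet(t^{N_0}\fg[[t]],\BV_{N_0}^\hbar)$. It has weights $\ge0$, and its part of weight $0$ is $\BC$. The part of weight $0$ of $C^\bullet(G[[t]],E_{0,0})$ is then $C^\bullet(G,\BC)=\BC$. This proves (b).
\end{proof}

\subsection{}\label{exceptional}

Let $N\ge2$, and take $N_0=N$. By Proposition \ref{estimate}(b),
$$\Hom(\CP_N\langle\chi\rangle,\CP_N\langle\chi'\rangle)=
\begin{cases}0&\text{if }\wt(\chi)<\wt(\chi'),\\ \BC&\text{if }\chi=\chi'.\end{cases}$$
So the objects $\CP_N\langle\chi\rangle$ form an exceptional collection. The triangulated category generated by finitely many of them is closed under direct summands.

Consequently, each $X\in\mathcal T_N$ has a canonical finite filtration with subquotients $m_\chi(X)\otimes\CP_N\langle\chi\rangle$. Here the $m_\chi$ are exact functors to perfect complexes of vector spaces. The complex $m_\chi(\CP_N\langle\chi'\rangle)$ is $\BC$ for $\chi=\chi'$ and is zero otherwise.

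\begin{cor}\label{conservative}
If $X\in\mathcal T_N$ and $F(X)=0$, then $X=0$.
\end{cor}

\begin{proof}
Suppose that $X\ne0$. Let $\chi$ have the least weight among the degrees with $m_\chi(X)\ne0$. The module $F(\CP_N)=\BW_N^\hbar$ has weights $\ge0$, and its part of weight $0$ is $\BC$. So the component of $F(X)$ of degree $\chi$ is $m_\chi(X)$, which is non-zero.
\end{proof}

\section{The Koszul resolution}\label{s:koszul}

\subsection{}

Let $2\le n\le N$. Let $K_{N,n}$ be the Koszul complex of $\ol\BV_N$ with respect to the invariant functions $p_{i,j}$, $nd_i\le j<Nd_i$. These functions vanish on $t^{-n}\fg[[t]]$, so there is a map $K_{N,n}\to\ol\BV_n$. For $n<N$ it is not a quasi-isomorphism. However:

\begin{prop}\label{koszul}
The map $\pi_*K_{N,n}\to\ol\CP_n$ is an isomorphism.
\end{prop}

\begin{proof}
By Proposition \ref{vanishing}, $F(\pi_*K_{N,n})$ is the Koszul complex of $A_N$ with respect to the same elements. It maps quasi-isomorphically to $A_n=F(\ol\CP_n)$. So $F$ kills the cone of our map. This cone lies in $\mathcal T_N$ by Proposition \ref{generation}, and it vanishes by Corollary \ref{conservative}.
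\end{proof}

\subsection{}

We draw two consequences, which will define the t-structure.

\begin{prop}\label{epi}
For $n\ge2$, the fiber $C$ of $\CP_{n+1}\to\CP_n$ is a finite extension of objects $\CP_{n+1}\langle\chi\rangle[q]$ with $q\ge0$.
\end{prop}

\begin{proof}
We have $C\in\mathcal T_{n+1}$. We must show that each $m_\chi(C)$ lies in cohomological degrees $\le0$.

By Proposition \ref{koszul}, $\ol C$ is a finite extension of objects $\ol\CP_{n+1}\langle\chi\rangle[q]$ with $q\ge0$. So each $m_\chi(\ol C)$ lies in degrees $\le0$. Consider the triangles
$$m_{\chi-(0,1)}(C)\to m_\chi(C)\to m_\chi(\ol C).$$
Since $m_{\chi-(0,j)}(C)=0$ for $j\gg0$, the claim follows by induction.
\end{proof}

\begin{prop}\label{coconnective}
For $n,m\ge2$, the complex $\uHom(\CP_n,\CP_m)$ has no cohomology in negative degrees.
\end{prop}

\begin{proof}
Use the weights of Sect.~\ref{weight} with $N_0=\max(n,m)$.

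\smallskip
\emph{Step 1.} Let $N\ge N_0$. By the Chevalley resolution, the fiber of $\CP_{N+1}\to\CP_N$ is an extension of the objects
$$\CP_{N+1,\Lambda^q\fg}\,\langle(-qN,q)\rangle\,[q-1],\qquad1\le q\le\dim\fg.$$
By Proposition \ref{estimate}(a), the cone of $\uHom(\CP_N,\CP_m)\to\uHom(\CP_{N+1},\CP_m)$ has weights $\ge N-a-C$, with $C$ independent of $N$. By Proposition \ref{corep}, the map
$$\uHom(\CP_N,\CP_m)\to\BW_m^\hbar$$
is therefore an isomorphism in any given range of weights bounded above, once $N$ is large. The element $\hbar$ acts injectively on $\BW_m^\hbar$. So in such a range, and for large $N$, the complex $\uHom(\ol\CP_N,\CP_m)$ lies in cohomological degree $1$.

\smallskip
\emph{Step 2.} By Proposition \ref{koszul}, for every $N\ge N_0$ the complex $\uHom(\ol\CP_n,\CP_m)$ is a finite extension of the complexes
$$\uHom(\ol\CP_N,\CP_m)\otimes\Lambda^q(\Theta_N)[-q],\qquad q\ge0.$$
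Here $\Theta_N$ has a basis dual to the $p_{i,j}$ with $nd_i\le j<Nd_i$. The vector dual to $p_{i,j}$ has weight $j+1-(N_0+\epsilon)d_i$. The pairs $(i,j)$ for which this is negative lie in a finite set independent of $N$. So the weights of $\Lambda^\bullet(\Theta_N)$ are bounded below independently of $N$.

Fix a degree $\chi$ and take $N$ large. By Step 1, the component of $\uHom(\ol\CP_n,\CP_m)$ of degree $\chi$ lies in cohomological degrees $\ge1$.

\smallskip
\emph{Step 3.} Up to a shift of grading, $\uHom(\ol\CP_n,\CP_m)$ is the fiber of $\hbar$ acting on $\uHom(\CP_n,\CP_m)$. By Step 2, $\hbar$ is surjective on $H^i\uHom(\CP_n,\CP_m)$ for $i<0$. The weights of this module are bounded below, by Propositions \ref{generation} and \ref{estimate}(b). Since $\wt(\hbar)>0$, the module is zero.
\end{proof}

\section{Proof of the equivalence}\label{s:end}

We now set $\hbar=1$ and write $\CH=\CH_c$, $\CW=\CW_c$. The indices $n,m,N$ are at least $2$ unless stated otherwise.

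\subsection{The t-structure}

By Propositions \ref{formal}(a) and \ref{generation}, the compact objects $\CP_n$ generate $\CH$. Give $\CH$ the t-structure for which $\CH^{\le0}$ is generated by them; see \cite[Sect.~19.2]{FG2}. Thus $X\in\CH^{\ge0}$ if and only if all the complexes $\Hom(\CP_n,X)$ lie in degrees $\ge0$. By Proposition \ref{coconnective} and Sect.~\ref{graded}, each $\CP_n$ belongs to the heart $\CH^\heartsuit$.

\begin{lem}\label{exact}
The functor $F$ is t-exact. For $X\in\CH^{\ge0}$, the map $H^0\Hom(\CP_n,X)\to H^0F(X)$ is injective. The functor $F$ is conservative on $\CH^+$.
\end{lem}

\begin{proof}
It is right t-exact because $F(\CP_n)=\BW_n$, and left t-exact by Proposition \ref{corep}.

By Proposition \ref{epi}, the fiber of $\CP_{n+1}\to\CP_n$ lies in $\CH^{\le0}$. So for $X\in\CH^{\ge0}$ the transition maps between the groups $H^0\Hom(\CP_n,X)$ are injective. With Proposition \ref{corep}, this gives the second assertion.

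If moreover $F(X)=0$, it follows that $X\in\CH^{\ge1}$. Repeating the argument gives $\Hom(\CP_n,X)=0$ for all $n$, and so $X=0$.
\end{proof}

\subsection{The heart}

On $\CH^\heartsuit$ the functor $F$ is exact and faithful, and it preserves direct sums. Every vector of $F(X)$ comes from a map $\CP_n\to X$. Hence every $X\in\CH^\heartsuit$ is a quotient of a sum of objects $\CP_n$.

The modes of $\CW$ act naturally on $F(X)$, and $F(X)$ is a quotient of a sum of modules $\BW_n$ compatibly with them. So $F(X)$ is a $\CW$-module.

\begin{prop}\label{heart}
The functor $F:\CH^\heartsuit\to\CW\md$ is an equivalence.
\end{prop}

\begin{proof}
We first show that every module map $\phi:\BW_n\to F(X)$ comes from a map $\CP_n\to X$. The vector $\phi(1_n)$ comes from some $f:\CP_N\to X$ with $N\ge n$. Then $F(f)$ is the composite $\BW_N\to\BW_n\to F(X)$, as both send $1_N$ to $\phi(1_n)$. So $F$ kills the restriction of $f$ to the kernel of the surjection $\CP_N\to\CP_n$. Since $F$ is faithful, $f$ factors through $\CP_n$.

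Thus $F$ is bijective on maps out of $\CP_n$. Every object of $\CH^\heartsuit$ has a presentation by sums of the $\CP_n$, so $F$ is fully faithful. By Lemma \ref{universal}, every $\CW$-module is the cokernel of a map between sums of the $\BW_n$. This map lifts to $\CH^\heartsuit$, so $F$ is essentially surjective.
\end{proof}

\subsection{End of the proof}

We claim that the realization functor $\bD^b(\CH^\heartsuit)\to\CH$ is fully faithful. By \cite[Sect.~19.3]{FG2}, it suffices to embed each $X\in\CH^\heartsuit$ into an object $J\in\CH^\heartsuit$ such that $H^i\Hom(X',J)=0$ for all $i>0$ and all $X'\in\CH^\heartsuit$.

Let $F^R$ be the right adjoint of $F:\CH\to\on{Vect}$, and put $J=F^RF(X)$. For $X'\in\CH^\heartsuit$, the complex
$$\Hom(X',J)=\Hom_\BC(F(X'),F(X))$$
lies in degree $0$. Taking $X'=\CP_n$, we see that $J\in\CH^{\ge0}$ and, by Proposition \ref{corep}, that $F(J)$ lies in degree $0$. By Lemma \ref{exact}, $J\in\CH^\heartsuit$. The unit $X\to J$ becomes a split injection after applying $F$, so it is injective. This proves the claim.

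Together with Proposition \ref{heart}, the claim identifies $\bD^b(\CW\md)$ with the bounded part of $\CH$. Under this identification $F$ is the forgetful functor, and $\BW_n$ corresponds to $\CP_n$. The last assertion also holds for $n=0,1$. Indeed, by Proposition \ref{generation} the objects $\CP_0$ and $\CP_1$ lie in the thick subcategory generated by $\CP_2$, and $F$ sends them to the modules $\BW_0$ and $\BW_1$.

The compact objects of $\CH$ form the thick subcategory generated by the $\CP_n$. It is thus equivalent to the thick subcategory of $\bD^b(\CW\md)$ generated by the $\BW_n$. Passing to ind-completions proves Main Theorem \ref{main}, and with it Main Theorems \ref{main ls} and \ref{main hc}. \qed

\end{document}
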